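\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={160mm,230mm},centering]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rk}[Thm]{Remark}
\newtheorem{Constr}[Thm]{Construction}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fX}{\mathfrak{X}}
\numberwithin{equation}{section}

\begin{document}

\title[Desingularization of analytic and formal threefolds]{Desingularization of analytic and formal threefolds in arbitrary characteristic}
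\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove resolution of singularities for rigid analytic spaces, Berkovich spaces and quasi-excellent formal schemes of dimension three, with no condition on the characteristic or on the ground field. The resolution preserves the locus of simple normal crossings, and for a quasi-compact space it is the blow-up of a single ideal. In particular, every smooth quasi-compact quasi-separated rigid surface over a discretely valued field has a regular formal model. The resolution of three-dimensional schemes by Cossart and Piltant is not known to be functorial, so it cannot be glued. We use it only over a discrete set of points, and treat the rest of the space canonically.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper deals with \emph{resolution of singularities} for non-archimedean analytic spaces and formal schemes, in positive and mixed characteristic. Such spaces are built from excellent rings, but they need not come from schemes.

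In characteristic zero, Schoutens proved a local form of embedded resolution for rigid spaces \cite{Sch}, and Temkin resolved rig-regular formal schemes \cite{T08}. Temkin then settled the general case by constructing a resolution of quasi-excellent $\mathbb{Q}$-schemes which commutes with regular morphisms \cite{T12,T18}. This functoriality makes the resolutions of the affine pieces agree on overlaps. The same reasoning works for surfaces in every characteristic, since Lipman's resolution \cite{Lip} is canonical.

In dimension three, Cossart and Piltant resolved all reduced separated quasi-excellent Noetherian \emph{schemes} \cite{CP19}. As they point out, this covers the ring of an affine formal scheme, and it equally covers an affinoid algebra. Their construction depends on many choices, however, and it is not known to be functorial (see the final remark of \cite{KW}). It therefore gives no way of passing from the affine pieces to the whole space. As far as we know, the global problem has remained open.

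We solve it here, without constructing a functorial resolution. By a \emph{space} we mean an object of one of the following four kinds:
\begin{itemize}
\item[(R)] a rigid analytic space over a complete, non-trivially valued non-archimedean field;
\item[(B)] a Hausdorff Berkovich analytic space over a complete non-archimedean field;
\item[(F)] a locally Noetherian formal scheme whose affine open subsets have quasi-excellent rings of functions;
\item[(S)] a locally Noetherian quasi-excellent scheme.
\end{itemize}
In case (F), dimension refers to the Krull dimension of the rings of functions. A \emph{boundary} on a reduced space $X$ is a locally finite family $D=(D_i)$ of reduced, nowhere dense closed subspaces. The pair $(X,D)$ is \emph{snc} where $X$ is regular and the $D_i$ are regular divisors meeting transversally. The locus where this fails is a closed subspace $\Sing(X,D)$. Section~\ref{Sec:charts} gives the precise definitions.

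\begin{Thm}\label{Thm:Main}
Let $X$ be a reduced space of dimension at most three, let $D$ be a boundary on $X$, and put $\Sigma=\Sing(X,D)$. There is a proper morphism $f\colon X'\to X$ with the following properties.
\begin{enumerate}
\item\label{It:snc} The space $X'$ is regular. It carries an snc boundary which consists of the proper transforms of the $D_i$ and of divisors whose union is $f^{-1}(\Sigma)$.
\item\label{It:local} Over every affine open subset, respectively affinoid domain, $f$ is the blow-up of an ideal with zero locus $\Sigma$. In particular, $f$ is an isomorphism away from $\Sigma$.
\item\label{It:global} If $X$ is quasi-compact, then $f$ is the blow-up of a coherent ideal of $\cO_X$ with zero locus $\Sigma$.
\end{enumerate}
\end{Thm}

The proof is given in Section~\ref{Sec:Proofs}. With the empty boundary, one obtains a resolution which does not change the regular locus. With a single boundary member, one sees that a regular, dense, Zariski open subset of a reduced proper rigid threefold has a regular compactification with simple normal crossings at infinity.

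The formal case has the following consequence. It applies, for instance, to non-algebraic proper smooth surfaces over $\mathbb{Q}_p$.

\begin{Thm}\label{Thm:models}
Let $K$ be a complete discretely valued field, and let $X$ be a regular, quasi-compact and quasi-separated rigid space over $K$ of dimension at most two. Every admissible formal model of $X$ has an admissible formal blow-up which is regular and whose reduced special fiber is a simple normal crossings divisor.
\end{Thm}

To prove Theorem~\ref{Thm:Main}, we first blow up the reduced singular locus of the pair and normalize, repeatedly. This involves no choice, so it is global. After localization at a point of codimension at most two, it becomes the classical resolution of a surface and of curves on it. Thus only a discrete set of points of $X$ remains to be treated. Over such a point any choice is harmless, provided that the center stays inside the fiber. The following statement supplies such a center.

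\begin{Thm}\label{Thm:fiber}
Let $A$ be a reduced quasi-excellent local ring of dimension three. Let $Y\to\Spec A$ be proper and birational, with $Y$ reduced, and let $F$ be its closed fiber. Let $D$ be a boundary on $Y$ with $\Sing(Y,D)\subset F$. Then there is an ideal $\cJ\subset\cO_Y$ with zero locus $F$ such that $Y'=\Bl_{\cJ}Y$ is regular, and such that the closures in $Y'$ of the $D_i\smallsetminus F$, together with the irreducible components of the closed fiber of $Y'$, form an snc boundary.
\end{Thm}

Several ingredients have precedents. Resolving over one generic point at a time is Temkin's localization method \cite[Proposition~2.3.4]{T08}, and Haution deduced resolution of schemes in codimension two from Lipman's theorem \cite[Theorem~2.1]{Hau}. In \cite{AQS}, a center along a torus orbit is studied on the two-dimensional local ring of the orbit and is spread out by means of its uniqueness. Preservation of the snc locus goes back to Szab\'o \cite{Sza} in characteristic zero. Section~\ref{Sec:comparison} explains why the existing methods do not give Theorem~\ref{Thm:Main} directly.

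\begin{Rk}
The new cases of Theorem~\ref{Thm:Main} are (R), (B) and (F). We include schemes because the proof is the same. For them, closely related projectivity statements appear in \cite[Section~2]{BMP} and \cite{KW}.
\end{Rk}

\begin{Rk}
We do not claim that $f$ is functorial, or that it is a sequence of blow-ups with regular centers. The theorems recalled in Section~\ref{Sec:review} are used only through their statements.
\end{Rk}

\section{A short review of resolution for schemes}\label{Sec:review}

All schemes in this section are Noetherian. Recall that a regular quasi-excellent scheme is excellent.

\begin{Thm}[Lipman {\cite[Introduction]{Lip}}]\label{Thm:Lipman}
Let $Y_0$ be a normal quasi-excellent scheme of dimension at most two. Let $Y_{n+1}$ be the normalization of the blow-up of $Y_n$ along its reduced singular locus. Then $Y_n$ is regular for large $n$.
\end{Thm}

\begin{Thm}[Cossart--Piltant]\label{Thm:CP}
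Let $Y$ be a reduced, separated, quasi-excellent scheme of dimension at most three.
\begin{enumerate}
\item\label{It:res} There is a proper birational morphism $Y'\to Y$, with $Y'$ regular, which is an isomorphism over the regular locus of $Y$.
\item\label{It:princ} Suppose that $Y$ is regular, and let $\cI$ be an ideal with nowhere dense zero locus. Then $\cI$ becomes invertible after finitely many blow-ups with regular centers lying over $V(\cI)$.
\end{enumerate}
\end{Thm}

Part~\eqref{It:res} is contained in \cite[Theorem~1.1]{CP19}. Part~\eqref{It:princ} is \cite[Proposition~4.4]{CP08}, in the form used in \cite[Section~4.1]{CP19}.

\begin{Thm}[Cossart--Jannsen--Saito {\cite[Theorem~1.4]{CJS}}]\label{Thm:CJS}
Let $W$ be a regular excellent scheme, and let $H\subset W$ be a simple normal crossings divisor, possibly empty. Let $Z\subset W$ be a reduced closed subscheme of dimension at most two, none of whose irreducible components lies in $H$. Then there is a composition $\pi\colon W'\to W$ of blow-ups with regular centers over $\Sing Z\cup(Z\cap H)$ with the following properties. The union $H'$ of $\pi^{-1}(H)$ and the exceptional locus is a simple normal crossings divisor, and the proper transform of $Z$ is regular and transversal to $H'$.
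\end{Thm}

We also need two general facts, due to Raynaud and Gruson. For a closed subset $F\subset Y$, an \emph{$F$-blow-up} of a $Y$-scheme is the blow-up of an ideal whose zero locus lies over $F$.

\begin{Lem}[{see \cite[Lemmas~2.1.4 and~2.1.5]{T08}}]\label{Lem:RG}
Let $Y$ be reduced and let $F\subset Y$ be closed and nowhere dense.
\begin{enumerate}
\item A composition of $F$-blow-ups is an $F$-blow-up.
\item Let $Y'\to Y$ be proper and birational, with $Y'$ reduced, and an isomorphism over $Y\smallsetminus F$. Then some $F$-blow-up of $Y$ factors through $Y'$.
\end{enumerate}
\end{Lem}

\section{Boundaries, charts, and models}\label{Sec:charts}

We begin with schemes.

\begin{Def}\label{Def:boundary}
Let $Y$ be a reduced Noetherian quasi-excellent scheme. A \emph{boundary} on $Y$ is a finite family $D=(D_i)$ of reduced, nowhere dense closed subschemes, called its \emph{members}. Empty members are ignored. The pair $(Y,D)$ is \emph{snc at} $y$ if $\cO_{Y,y}$ is regular and the members through $y$ are cut out at $y$ by distinct elements of one regular system of parameters. We write $\Sing(Y,D)$ for the set of points where the pair is not snc.
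\end{Def}

\begin{Lem}\label{Lem:sing}
The set $\Sing(Y,D)$ is closed and nowhere dense. If $g\colon Y'\to Y$ is a regular morphism of Noetherian schemes, then $(Y',g^{-1}D)$ is snc at $y'$ if and only if $(Y,D)$ is snc at $g(y')$.
\end{Lem}

\begin{proof}
For a set $J$ of indices, let $D_J$ be the scheme-theoretic intersection of the $D_j$, $j\in J$, with $D_\emptyset=Y$. The pair is snc at $y$ exactly when, for every $J$ with $y\in D_J$, the ring $\cO_{D_J,y}$ is regular of dimension $\dim\cO_{Y,y}-|J|$. Regular loci are open by quasi-excellence, and a regular sequence remains regular near $y$. So the snc locus is open. It contains the generic points of $Y$.

If $y=g(y')$, the local homomorphisms $\cO_{D_J,y}\to\cO_{g^{-1}D_J,y'}$ are flat, and they all have the same regular closed fiber. Hence they preserve and reflect regularity, and they all raise the dimension by the same amount.
\end{proof}

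\begin{Ex}
The lemma needs the members to be specified. Over a valued field of residue characteristic different from $2$, the curve $y^2=x^2+x^3$ is irreducible in the unit bidisc, but has two regular transversal components in a smaller bidisc. Viewed as a boundary with one member, it fails to be snc at the origin in both.
\end{Ex}

Now let $X$ be a reduced space of dimension at most three. A \emph{chart} of $X$ is an affine open subset in cases (F) and (S), an admissible affinoid open subset in case (R), and an affinoid domain in case (B). For a chart $U$ put $S_U=\Spec\cO_X(U)$. We use the following standard facts.

\begin{itemize}
\item[(C1)] The scheme $S_U$ is reduced, Noetherian, quasi-excellent and of dimension at most three. For charts $V\subset U$, the morphism $S_V\to S_U$ is regular.
\item[(C2)] Coherent sheaves on $X$ correspond to families of coherent sheaves on the $S_U$ which are compatible with pullback along all $S_V\to S_U$.
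\item[(C3)] A projective $S_U$-scheme $Y$ gives a proper space $Y^\sharp$ over $U$, by analytification in cases (R) and (B), by completion in case (F), and with $Y^\sharp=Y$ in case (S). This commutes with blow-ups and with shrinking $U$. The space $Y^\sharp$ is covered by charts $W$ for which the natural morphism $S_W\to Y$ is regular.
\end{itemize}
For excellence and regularity in the analytic cases, see \cite{Kie} and \cite[Th\'eor\`emes~2.13 and~3.3]{Duc}. In the formal case, one uses that the map from a quasi-excellent ring to an adic completion of it is regular; see \cite[Sections~2.1 and~3.1]{T08}.

These facts allow us to work with schemes throughout.

\begin{Def}\label{Def:model}
A \emph{model} $Y$ of $X$ is a family of proper birational morphisms $Y_U\to S_U$, with $Y_U$ reduced, together with transitive identifications
\[
Y_V=Y_U\times_{S_U}S_V\qquad\text{for charts }V\subset U.
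\]
A \emph{closed subscheme} of $Y$ is a compatible family of closed subschemes of the $Y_U$. A \emph{boundary} on $Y$ is a family of closed subschemes which induces a boundary on every $Y_U$. In particular, only finitely many members are non-empty on a given $Y_U$.
\end{Def}

The space $X$ itself is represented by the model $(S_U)$, and this defines boundaries on $X$. By (C1) and Lemma~\ref{Lem:sing}, the reduced schemes $\Sing(Y_U,D_U)$ form a closed subscheme $\Sing(Y,D)$ of $Y$. Zero loci, preimages and closures are always understood on the schemes $Y_U$. In Theorem~\ref{Thm:Main}, the proper transform of $D_i$ is the closure of the preimage of $D_i\smallsetminus\Sigma$.

Blow-ups, schematic closures and proper direct images commute with flat base change. Reduction and normalization commute with regular base change \cite[IV, \S\S6.5 and~6.14]{EGA}. So all these operations make sense for models.

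The next lemma describes the one situation in which a construction on a single chart extends to all of them.

\begin{Lem}\label{Lem:points}
Let $P\subset X$ be a reduced closed subspace such that every $P_U\subset S_U$ is a finite set of points of codimension three.
\begin{enumerate}
\item The subspace $P$ is a discrete set of points of $X$, and each $x\in P$ is cut out by a coherent ideal $\mm_x$.
\item Let $Y$ be a model of $X$, let $x\in P$, and let $U$ be a chart containing $x$. Every closed subscheme of $Y_U$ supported over $x$ extends uniquely to a closed subscheme of $Y$ supported over $x$.
\end{enumerate}
\end{Lem}

\begin{proof}
The points of $P_U$ are maximal ideals, since $\dim S_U\le3$. In case (R), they are points of $U$ by definition. In case (B), the analytic dimension drops at each step of a chain of prime ideals. So a prime of height three cuts out a space of dimension zero, that is, a rigid point. In case (F), every maximal ideal of $\cO_X(U)$ is open. Hence in cases (F) and (S), the subspace $P$ is a locally Artinian scheme. This proves (1).

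The sheaf $\cO_X/\mm_x^n$ is supported at the single point $x$. So its ring of sections $A_{x,n}$ is the same on all charts containing $x$. Any two such charts contain a third one. Consequently the scheme
\[
Y_{x,n}=Y_V\times_{S_V}\Spec A_{x,n}
\]
is canonically independent of the chart $V\ni x$. A closed subscheme of $Y_U$ supported over $x$ is a closed subscheme of $Y_{x,n}$ for some $n$. We use this subscheme on every chart containing $x$, and the empty one on the other charts.
\end{proof}

\section{Normalized blow-ups, transforms, and the canonical sequence}\label{Sec:canonical}

We need to recognize a composition of blow-ups and normalizations as a single blow-up, in a way that is compatible with change of chart.

\begin{Def}
Let $g\colon Y\to S$ be a proper birational morphism of reduced Noetherian schemes, and let $T\subset S$ be closed. A \emph{polarization of $g$ over $T$} is an effective Cartier divisor $E$ with support $g^{-1}(T)$ such that $\cO_Y(-E)$ is $g$-ample. We also require $g$ to be an isomorphism over $S\smallsetminus T$.
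\end{Def}

The exceptional divisor of the blow-up of an ideal is a polarization over its zero locus. Suppose that $E_1$ polarizes $g_1\colon Y_1\to S$ over $T_1$, and that $E_2$ polarizes $g_2\colon Y_2\to Y_1$ over $T_2$. By \cite[II, 4.6.13]{EGA}, the divisor
\begin{equation}\label{eq:compose}
E_2+m\,g_2^*E_1
\end{equation}
then polarizes $g_1g_2$ over $T_1\cup g_1(T_2)$ for all large $m$.

\begin{Lem}\label{Lem:polarization}
Let $E$ polarize $g\colon Y\to S$ over $T$, and put $\cL_n=g_*\cO_Y(-nE)$. For all sufficiently divisible $n>0$, the sheaf $\cL_n$ is an ideal of $\cO_S$ with zero locus $T$, and $Y=\Bl_{\cL_n}S$.
\end{Lem}

\begin{proof}
The $\cO_S$-algebra $\cL_0=g_*\cO_Y$ is finite, contains $\cO_S$, and equals it away from $T$. Each $\cL_n$ is an ideal of $\cL_0$. By ampleness, $\bigoplus_n\cL_n$ is finitely generated and $Y=\Proj\bigoplus_n\cL_n$. Choose $d>0$ with $\cL_{dk}=\cL_d^k$ for all $k\ge1$.

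The morphism $Y\to\Spec_S\cL_0$ is surjective, and $E$ has support $g^{-1}(T)$. So the zero locus of $\cL_d$ in $\Spec_S\cL_0$ is the whole preimage of $T$. It therefore contains the zero locus of the conductor of $\cO_S\subset\cL_0$. For large $k$ it follows that $\cL_{dk}=\cL_d^k$ lies in the conductor, hence in $\cO_S$. The Rees algebra of this ideal agrees in positive degrees with a Veronese subalgebra of $\bigoplus_n\cL_n$.
\end{proof}

\begin{Constr}[The transform of a pair]\label{Constr:step}
Let $(Y,D)$ be as in Definition~\ref{Def:boundary}. Suppose that $\Sing(Y,D)=C\sqcup C'$ with $C$ and $C'$ closed, and give $C$ its reduced structure. Define $g\colon Y^+\to Y$ to be
\begin{itemize}
\item the normalization of the blow-up along $C$, over $Y\smallsetminus C'$;
\item the identity, over $Y\smallsetminus C$.
\end{itemize}
The two prescriptions agree on the overlap, where $Y$ is regular. The scheme-theoretic preimage of $C$ polarizes $g$ over $C$.

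The boundary $D^+$ consists of the closures of the $g^{-1}(D_i\smallsetminus C)$ and of one new member, the reduced preimage of $C$. We call $(Y^+,D^+)$ the \emph{transform of $(Y,D)$ with center $C$}.
\end{Constr}

\begin{Lem}\label{Lem:surface}
Suppose that $\dim Y\le2$. If we repeatedly form the transform with center the whole of $\Sing(Y,D)$, we reach an snc pair after finitely many steps.
\end{Lem}

\begin{proof}
We first check that a transform $(Y^+,D^+)$ is snc at every point $\eta$ of codimension one. This is clear if $\eta$ does not lie over the center. If it does, it lies on the new member. It lies on no other member, because it would be a generic point of that member, and those generic points do not lie over the center. Since $Y^+$ is normal and the new member is reduced, the pair is snc at $\eta$.

From the second step on, the center is thus a finite set of closed points of codimension two in a normal scheme. It contains all the singular points of that scheme. Blowing up a regular point creates no singular point. So the scheme is regular after finitely many steps, by Theorem~\ref{Thm:Lipman}.

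What remains is embedded resolution of curves. After one more step, the members are reduced divisors without common components. At each step we blow up all their singular points. Their normalizations are finite, so they eventually become regular, while the new members are regular from the start. From then on, each new member is transversal to all the others. The intersection multiplicity of two tangent members drops when their common point is blown up. Hence all members are eventually pairwise transversal. One last step removes the points lying on three or more members.
\end{proof}

We now apply Construction~\ref{Constr:step} to a space.

\begin{Thm}\label{Thm:canonical}
Let $X$, $D$ and $\Sigma$ be as in Theorem~\ref{Thm:Main}. There is a canonical sequence of transforms of models with boundary
\[
(X,D)=(Y_0,D^0)\longleftarrow(Y_1,D^1)\longleftarrow(Y_2,D^2)\longleftarrow\cdots,
\]
with centers over $\Sigma$, which is eventually constant on each chart. Let $(Y,D^Y)$ be its limit, and let $P\subset X$ be the image of $\Sing(Y,D^Y)$. Then every $P_U$ is a finite set of points of codimension three. Moreover, $\Sigma$ is the union of $P$ and the first center.
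\end{Thm}

\begin{proof}
Suppose that $(Y_n,D^n)$ has been constructed. For a chart $U$, let $B_{n,U}\subset S_U$ be the image of its singular locus. This is a closed set, compatible with change of chart. Let $B'_{n,U}$ be the union of its irreducible components of codimension at most two, and $B''_{n,U}$ the union of the other components. The latter are closed points, since $\dim S_U\le3$. Hence
\begin{equation}\label{eq:split}
B_{n,U}=B'_{n,U}\sqcup B''_{n,U}.
\end{equation}

This decomposition is also compatible with change of chart. Indeed, let $Z\subset S_U$ be closed, and let $z'$ be a generic point of its preimage in $S_V$. By flatness, $z'$ maps to a generic point $z$ of $Z$. It is a generic point of the fiber over $z$, so $\dim\cO_{S_V,z'}=\dim\cO_{S_U,z}$.

Define $(Y_{n+1},D^{n+1})$ as the transform whose center is the part of $\Sing(Y_n,D^n)$ lying over $B'_n$. This part is open and closed in the singular locus by \eqref{eq:split}. The result is again a model with boundary, by the compatibilities in Section~\ref{Sec:charts}.

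Fix $U$. Nothing changes away from $B_{n,U}$, so $B_{n+1,U}\subset B_{n,U}$. As $S_U$ is Noetherian, this chain stabilizes at a closed set $P_U$. Suppose that $P_U$ contains a point $s$ with $\dim\cO_{S_U,s}\le2$. Localize the sequence along $\Spec\cO_{S_U,s}\to S_U$. The image of this morphism misses all the sets $B''_{n,U}$. So the localized sequence is the one in Lemma~\ref{Lem:surface}, and it reaches an snc pair. Then $s\notin B_{n,U}$ for large $n$, a contradiction.

Thus $P_U$ is a finite set of points of codimension three. For large $n$ the set $B'_{n,U}$ is empty, so the sequence is constant on $U$ from then on. Finally, nothing is ever changed over $B''_0$. Hence $B''_0\subset P\subset\Sigma=B'_0\cup B''_0$.
\end{proof}

\section{Proofs}\label{Sec:Proofs}

We prove Theorem~\ref{Thm:fiber} first, and then deduce Theorems~\ref{Thm:Main} and~\ref{Thm:models}. The delicate point in Theorem~\ref{Thm:fiber} is that no center may leave the closed fiber. A direct use of Theorem~\ref{Thm:CJS} would allow the curves $D_i\cap D_j$ to be blown up, so we treat these curves by hand.

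\begin{proof}[Proof of Theorem~\ref{Thm:fiber}]
By Lemma~\ref{Lem:RG}, we may replace $Y$ by an $F$-blow-up finitely many times. Each time we again write $F$ for the closed fiber, and we replace $D_i$ by the closure of $D_i\smallsetminus F$. Since $Y\to\Spec A$ is birational and of finite type, the dimension inequality gives $\dim Y\le3$ and
\begin{equation}\label{eq:dim}
\dim\cO_{Y,y}\le2\qquad\text{for }y\notin F.
\end{equation}

\smallskip
\noindent\emph{Step 1: making $Y$ regular.}
This step follows an argument of Temkin recorded in \cite[Section~2]{BMP}. Theorem~\ref{Thm:CP}\eqref{It:res} gives a proper birational morphism $Y_1\to Y$, with $Y_1$ regular, which is an isomorphism away from $F$. By Lemma~\ref{Lem:RG}, some $F$-blow-up $Y_2=\Bl_{\cK}Y$ factors through $Y_1$. We multiply $\cK$ by the maximal ideal $\mm$ of $A$, so that $\mm\cO_{Y_2}$ is invertible.

Theorem~\ref{Thm:CP}\eqref{It:princ} gives a regular $F$-blow-up $Y_3=\Bl_{\cK'}Y_1$ on which $\cK$ is invertible. Hence $Y_3$ maps to $Y_2$. By the universal property of blow-ups, there are morphisms in both directions between $Y_3$ and $\Bl_{\cK'\cO_{Y_2}}Y_2$. They are mutually inverse, because they are so on a dense open set and the schemes are reduced and separated. Thus $Y_3\to Y_2\to Y$ is a composition of $F$-blow-ups.

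We may now assume that $Y$ is regular and that $\mm\cO_Y$ is invertible. Both properties persist in the steps below. The $D_i$ are reduced Cartier divisors. They have no common component, and no component inside $F$.

\smallskip
\noindent\emph{Step 2: the double curves.}
By a \emph{double curve} we mean an irreducible component $C$ of some $D_i\cap D_j$, $i\ne j$, which is not contained in $F$. Call a point of $C$ \emph{ordinary} if the pair is snc there and exactly two members pass through it. By \eqref{eq:dim}, the generic point of $C$ has codimension two and is ordinary. The other points of $C$ have codimension three. They therefore lie in $F$, are closed, and are finite in number.

We will make all points of all double curves ordinary. To treat one curve, we modify $Y$ only over its non-ordinary points. This creates no new double curve, and it does not affect a double curve all of whose points are ordinary. So it suffices to treat a single $C\subset D_i\cap D_j$.

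After blowing up singular points of $C$ finitely often, we may assume that $C$ is regular. Let $y\in C$ be a non-ordinary point, and put $R=\cO_{Y,y}$. Choose a regular system of parameters $(a,b,t)$ such that $I=(a,b)$ is the ideal of $C$. Let $v$ be the valuation of the discrete valuation ring $R/I$, so that $v(t)=1$.

If we blow up $y$, the proper transform of $C$ is isomorphic to $C$. Its point over $y$ has the parameters
\[
(a',b',t)=(a/t,\ b/t,\ t).
\]
If $h\in R$ has order $e$ at $y$, the proper transform of $V(h)$ has the equation $h'=h/t^e$ there. We follow this point through the blow-ups below, keeping the notation.

\smallskip
(a) Let $h$ be the equation of a member other than $D_i$ and $D_j$ which passes through $y$. This member does not contain $C$, so $v(h|_C)$ is finite. It drops by $e\ge1$ when we blow up $y$. After finitely many blow-ups, only $D_i$ and $D_j$ pass through our point.

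\smallskip
(b) Let $h=\alpha a+\beta b$ be the equation of $D_i$ or of $D_j$. Its class in the free $R/I$-module $I/I^2$ is non-zero, since the pair is snc at the generic point of $C$. Let
\[
\mu(h)=\min\{v(\alpha|_C),\,v(\beta|_C)\}<\infty
\]
be the order of this class. From $h'=t^{1-e}(\alpha a'+\beta b')$ we obtain
\[
\mu(h')=\mu(h)+1-e.
\]
If $\mu(h)>0$, then $\alpha$ and $\beta$ are non-units, so $e\ge2$ and $\mu$ drops. If $\mu(h)=0$, then $e=1$ and $\mu$ remains zero. After finitely many blow-ups, we have $\mu=0$ for both $D_i$ and $D_j$.

\smallskip
(c) We can now choose $a$ to be the equation of $D_i$. Write $\alpha a+\beta b$ for the equation of $D_j$, and put $k=v(\beta|_C)$. This number is finite, because $D_i$ and $D_j$ are transversal at the generic point of $C$. If $k=0$, the point $y$ is ordinary.

Suppose that $k>0$. Then $\alpha$ is a unit by (b). Blow up $y$. The proper transform of $D_i$ meets the exceptional plane in a line $L$. This is a regular closed subscheme lying over $y$, with local equations $a'=t=0$. The proper transform of $D_j$ has the equation $\alpha a'+\beta b'$. Since $\beta$ vanishes at $y$, it is now divisible by $t$, so this equation has order one along $L$.

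Next blow up $L$. The proper transform of $C$ is again isomorphic to $C$. Its point over $y$ has the parameters $(a'',b',t)$ with $a''=a'/t$, and the two members have the equations
\[
a''\qquad\text{and}\qquad\alpha a''+(\beta/t)\,b'.
\]
We are back in the same situation, with $k-1$ in place of $k$. By induction, the point becomes ordinary.

\smallskip
\noindent\emph{Step 3: making $D$ snc.}
Let $\Gamma$ be the union of the double curves, and let $H=\bigcup_iD_i$, with its reduced structure. Every point of $\Gamma$ is ordinary, so $\Sing H$ coincides with $\Gamma$ in a neighborhood of $\Gamma$. The two sets also coincide outside $F$. Therefore
\[
\Sing H=\Gamma\sqcup\Gamma',\qquad\text{with }\Gamma'\subset F\text{ closed in }Y.
\]
Apply Theorem~\ref{Thm:CJS} to the subscheme $H\smallsetminus\Gamma$ of $Y\smallsetminus\Gamma$, with the empty divisor. The centers lie over $\Gamma'$, so these blow-ups extend by the identity across $\Gamma$, and they are $F$-blow-ups. Afterwards $H$ is regular away from $\Gamma$. There its members are regular and pairwise disjoint, since they have no common component. Nothing has changed near $\Gamma$. Hence $(Y,D)$ is snc.

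\smallskip
\noindent\emph{Step 4: adding the fiber.}
The reduced fiber $F$ is a divisor with no component in $H$. Apply Theorem~\ref{Thm:CJS} with $Z=F$ and the simple normal crossings divisor $H$. All centers lie over $F$, and the preimage of $H\cup F$ becomes a simple normal crossings divisor. The irreducible components of each $D_i$ were disjoint, and so are their proper transforms. Thus the proper transforms of the $D_i$ and the components of the new closed fiber form an snc boundary.

The composition of all four steps is the blow-up of an ideal whose zero locus lies in the original fiber. Multiplying this ideal by $\mm$ does not change the blow-up, and makes its zero locus equal to that fiber.
\end{proof}

We can now pass from a single fiber to the whole space.

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Let $(Y,D^Y)$ and $P$ be given by Theorem~\ref{Thm:canonical}. By Lemma~\ref{Lem:points}, $P$ is a discrete set of points, with finitely many in each chart.

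For each $x\in P$ choose a chart $U_x$ containing $x$. Let $A_x$ be the local ring of $S_{U_x}$ at $x$. It is reduced, quasi-excellent and of dimension three. The pair obtained from $(Y,D^Y)$ over $\Spec A_x$ is snc away from the closed fiber. Theorem~\ref{Thm:fiber} therefore provides a center supported on that fiber. It is a closed subscheme of an infinitesimal neighborhood of the fiber, hence of $Y_{U_x}$. By Lemma~\ref{Lem:points}, it extends to a closed subscheme $Z_x$ of the model $Y$.

The $Z_x$ are pairwise disjoint, and only finitely many are non-empty on any chart. Let $Y'$ be the blow-up of $Y$ along their union. Let $D'$ consist of the proper transforms of the members of $D^Y$, and of the irreducible components of the fibers of $Y'$ over the points of $P$. These components are closed subschemes of the model $Y'$, again by Lemma~\ref{Lem:points}.

We check that $(Y'_U,D'_U)$ is snc for every chart $U$. Away from $P_U$, it agrees with $(Y_U,D^Y_U)$, which is snc there. Let $x\in P\cap U$, and choose a chart $V$ with $x\in V\subset U\cap U_x$. The morphisms
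\[
Y'_{U}\longleftarrow Y'_V\longrightarrow Y'_{U_x}
\]
are regular, and they identify the three fibers over $x$. The pair on the right is snc along its fiber, by the choice of $Z_x$. By Lemma~\ref{Lem:sing}, so is the pair in the middle, and then so is the pair on the left.

All our centers lie over $\Sigma$, and $\Sigma$ is the union of $P$ and the first center. So the new members of $D'$ have the preimage of $\Sigma$ as their union, and the other members are the proper transforms of the $D_i$. On each chart only finitely many steps are non-trivial. By \eqref{eq:compose}, the morphism $Y'_U\to S_U$ has a polarization over $\Sigma_U$. By Lemma~\ref{Lem:polarization}, it is the blow-up of an ideal with zero locus $\Sigma_U$. The spaces $(Y'_U)^\sharp$ glue, by (C3) and the identifications in Definition~\ref{Def:model}, to a proper morphism $f\colon X'\to X$. The induced boundary is snc by (C3) and Lemma~\ref{Lem:sing}. This proves \eqref{It:snc} and \eqref{It:local}.

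Finally, suppose that $X$ is quasi-compact, and cover it by finitely many charts. Then the sequence of transforms is finite. The polarization of each step is a closed subscheme of the corresponding model. We choose the integers $m$ in \eqref{eq:compose} large enough for all charts of the covering. This gives one divisor $E$ on the model $Y'$ which is a polarization on each of these charts. By flat base change and (C2), the direct images of the sheaves $\cO_{Y'_U}(-nE)$ form a coherent sheaf $\cL_n$ on $X$. Choose $n$ so that Lemma~\ref{Lem:polarization} applies on each chart of the covering. Then $\cL_n$ is an ideal of $\cO_X$ with zero locus $\Sigma$, and $X'$ is its blow-up. This proves \eqref{It:global}.
\end{proof}

\subsection{From formal threefolds to models of rigid surfaces}

Let $K^\circ$ be the valuation ring of a complete discretely valued field $K$, and let $\varpi$ be a uniformizer. A formal $K^\circ$-scheme is \emph{admissible} if it is flat and topologically of finite type. An \emph{admissible formal blow-up} is the blow-up of an ideal containing a power of $\varpi$. By Raynaud's theorem \cite{BL}, every quasi-compact quasi-separated rigid space over $K$ is the generic fiber of an admissible formal scheme.

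\begin{proof}[Proof of Theorem~\ref{Thm:models}]
Let $\fX$ be an admissible formal model of $X$, and let $A$ be the ring of an affine open subset. It is excellent by Valabrega's theorems \cite{Val75,Val76}. The affinoid algebra $A[1/\varpi]$ is regular of dimension at most two. By flatness, $A$ is reduced of dimension at most three. So $\fX$ is a quasi-compact space of kind (F) to which Theorem~\ref{Thm:Main} applies.

Let $D$ consist of the reduced irreducible components of the special fiber. Since $A[1/\varpi]$ is regular, $\Sing(\fX,D)$ is contained in $V(\varpi)$ on every chart. The ideal given by Theorem~\ref{Thm:Main}\eqref{It:global} therefore contains a power of $\varpi$. Its blow-up is regular, and the reduced special fiber of the blow-up is the union of an snc boundary.
\end{proof}

The proof also shows that the blow-up does not change the open part of $\fX$ which already has the required form, for example its smooth locus.

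\section{Comparison with other methods}\label{Sec:comparison}

We close by relating the argument to other ways of leaving the category of schemes.

\subsection{Extension of centers}
On a Noetherian scheme, a center chosen at the generic point of a subvariety extends by taking its closure. This underlies the localization method of \cite{T08}, which needs no functoriality. The method also applies to rig-regular formal schemes, where all ideals involved are open. Combined with Theorem~\ref{Thm:fiber}, it offers another route to Theorem~\ref{Thm:models}. On analytic spaces, however, centers need not extend, and neither do non-open ideals on formal schemes.

\begin{Ex}
Let $X$ be the closed unit polydisc with coordinates $x,y,z$, and let $U$ be given by $|x|\le|c|$, where $0<|c|<1$. Let $g(x)\ne0$ be an analytic function on the open unit disc with infinitely many zeros. The ideal
\[
\cI=(y-g(x)z,\ z^2)\subset\cO_U
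\]
is supported on the line $y=z=0$, which is Zariski closed in $X$.

Suppose that $\cI$ extended to a coherent ideal on $X$. Taking linear parts along the line, we would find functions $h_1$ and $h_2\ne0$ on the closed unit disc with $h_1=gh_2$ for $|x|\le|c|$. This identity would hold on the whole open disc. Then $h_1$ would be non-zero with infinitely many zeros, which is impossible.
\end{Ex}

Thus even a choice made along a global curve may fail to extend. This is why Theorem~\ref{Thm:canonical} makes no choices, and why Theorem~\ref{Thm:fiber} makes them only inside a fiber.

\subsection{Algebraization and coverings}
Elkik's theorem \cite{Elk} algebraizes affine formal schemes with smooth generic fiber. It does not apply to non-affine formal schemes or to singular generic fibers. Hartl constructs semistable models in every dimension \cite{Har}, but only after extending the ground field and passing to an \'etale covering. Theorem~\ref{Thm:models} changes neither the field nor the surface. In return, it allows multiplicities in the special fiber.

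\subsection{Higher dimensions}
Resolution of singularities in large characteristic is the subject of the recent report \cite{PS}, on which nothing above depends. Our argument does not carry a resolution theorem for schemes over to analytic spaces of arbitrary dimension. Indeed, the canonical sequence only removes the singularities over points of codimension at most two. From dimension four on, the remaining locus can have positive dimension, and Lemma~\ref{Lem:points} no longer applies to it.

\end{document}
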